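\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dtwo}{\det\nolimits_2}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Dispersive decay for KP-II]{Dispersive decay and scattering for large solutions\\of the KP-II equation}
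\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every real solution of the KP-II equation with initial data in $L^1(\R^2)\cap L^2(\R^2)$ decays like $|t|^{-1}$ in $L^\infty$ and scatters in $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of the Kadomtsev--Petviashvili II equation
\begin{equation}\label{KP}
\begin{cases}
\partial_t u+\partial_x^3u+6u\partial_xu+3\partial_x^{-1}\partial_y^2u=0\\
u(0)=u_0\in L^2(\R^2),
\end{cases}
\end{equation}
the basic model for long waves with weak transverse dependence. The associated linear group $S(t)$ is the Fourier multiplier with symbol $e^{it(\xi^3-3\eta^2/\xi)}$. The equation is invariant under the scaling
$$
u(t,x,y)\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y),\qquad\lambda>0,
$$
which preserves neither the $L^1$ nor the $L^2$ norm, but does preserve the product
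\begin{equation*}
\beta=\beta(u_0):=\|u_0\|_{L^1}\|u_0\|_{L^2}^2.
\end{equation*}

Global well-posedness is due to Bourgain \cite{Bourgain}. We use it in the following form.

\begin{theorem}[Bourgain]\label{T:B}
Each real $u_0\in L^2(\R^2)$ generates a solution $u\in C(\R;L^2)$ of
\begin{equation}\label{Duhamel}
u(t)=S(t)u_0-3\int_0^tS(t-t')\,\partial_x\bigl(u^2\bigr)(t')\,dt'
\end{equation}
with $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$. For each $t$, the map $u_0\mapsto u(t)$ is continuous on $L^2$ and sends $H^2$ into $H^2$.
\end{theorem}

This theorem says nothing about large times. The line solitons of \eqref{KP} have infinite $L^2$ norm, and localized solutions have long been expected to disperse regardless of their size; see \cite{KS} and the references there. The benchmark is the linear estimate
\begin{equation}\label{linear}
\|S(t)u_0\|_{L^\infty}\lesssim|t|^{-1}\|u_0\|_{L^1}
\end{equation}
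from \cite{Saut}. We show that the nonlinear flow obeys the same estimate and is asymptotically linear. In all three theorems, $u$ is the solution from Theorem~\ref{T:B}.

\begin{theorem}\label{T:decay}
For every real $u_0\in L^1(\R^2)\cap L^2(\R^2)$,
\begin{equation}\label{decay}
\sup_{t\neq0}\,|t|\,\|u(t)\|_{L^\infty}\le C(\beta)\|u_0\|_{L^1}.
\end{equation}
\end{theorem}

\begin{theorem}\label{T:scat}
For every real $u_0\in L^1(\R^2)\cap L^2(\R^2)$ there is $u_\infty\in L^2(\R^2)$ such that
$$
\lim_{t\to\pm\infty}\|u(t)-S(t)u_\infty\|_{L^2}=0.
$$
In particular, the past and future asymptotic states coincide.
\end{theorem}

Both rest on a scale-invariant bound, uniform in time, for the Lax operator.

\begin{theorem}\label{T:Jost}
For every real $u_0\in L^1(\R^2)\cap L^2(\R^2)$, $t\in\R$, and $k\in\C$, the equation
\begin{equation}\label{heat}
\partial_ym=\partial_x^2m+2k\partial_xm+Vm
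\end{equation}
with $V=u(t)$ has a distributional solution satisfying $C(\beta)^{-1}\le|m|\le C(\beta)$.
\end{theorem}

No smallness, smoothness, spatial weight, or constraint on $\int u_0\,dx$ is assumed. The rate in \eqref{decay} is optimal for every $u_0\ne0$: by Theorem~\ref{T:scat}, a fixed portion of the $L^2$ norm stays in a ball of radius $O(|t|)$.

The form of \eqref{decay}, and the argument that closes its proof, come from the work of Fan, Killip, Visan, and Zhao \cite{FKVZ} on the mass-critical Schr\"odinger equation. Their idea is to let the non-critical norm enter through a single factor and to control all other factors at the scaling-critical level. The kernels that then arise belong only to weak Lebesgue spaces and are absorbed by Lorentz norms of the solution. In their three-dimensional argument, the time-weighted norm also enters with fractional powers, through interpolation with the conserved mass.

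They apply this to the Duhamel formula, which the derivative in \eqref{Duhamel} prevents us from doing. Our substitute is an exact formula for $u(t)$ as an integral of $u_0$ against a product of two Airy integrals, one of which involves the functions $m$; see Proposition~\ref{P:formula}. Theorem~\ref{T:Jost} takes the place of the critical spacetime bound. The derivative falling on $m$ costs the Lorentz norm $\|u(t)\|_{L^{3,1}}$, and for $X=t\|u(t)\|_{L^\infty}$ we arrive at
\begin{equation*}
X\le C(\beta)\|u_0\|_{L^1}\bigl[1+\|u_0\|_{L^2}^{2/3}X^{1/3}\bigr].
\end{equation*}
Theorems~\ref{T:Jost}, \ref{T:decay}, and \ref{T:scat} are proved in Sections~\ref{S:3}, \ref{S:4}, and \ref{S:5}, respectively.

Our constant $C(\beta)$ grows doubly exponentially. We do not know whether $\beta$ can be replaced by a single critical norm, and we do not treat large data lying only in the critical Sobolev space $\dot H^{-1/2,0}$.

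\subsection*{Prior work}
The decay and scattering theorems for \eqref{KP} that we know of concern small data. Hadac, Herr, and Koch \cite{HHK} proved scattering for data small in $\dot H^{-1/2,0}$; this space does not contain Gaussians. Hayashi and Naumkin \cite{HN} obtained pointwise decay and asymptotics for data small in weighted Sobolev spaces of high order. Asymptotics based on the small-data inverse scattering transform are discussed in \cite{Kiselev}. For large data, de Bouard and Martel \cite{dBM} excluded $L^2$-compact solutions moving to the right. Mendez, Mu\~noz, Poblete, and Pozo \cite{MMPP} proved local decay in growing regions along a sequence of times. We are not aware of an earlier proof of \eqref{decay}, even for small $\beta$.

The inverse scattering transform for \eqref{KP} was found by Ablowitz, Bar Yaacov, and Fokas \cite{ABF} and justified for small data by Wickerhauser \cite{Wick}. Grinevich and Novikov \cite{GN} observed that Vekua's theory \cite{Vekua} solves such inverse problems without smallness. Closest to our Section~\ref{S:3} is Grinevich's theorem \cite{Grinevich} that the direct problem is nonsingular for all real, exponentially decaying potentials. We prove a quantitative version, which extends to $L^1\cap L^2$. Extracting a priori bounds from a regularized determinant is in the spirit of \cite{KVZ}. Nachman, Regev, and Tataru \cite{NRT} earlier used a $\dbar$-problem to prove large-data scattering, for the defocusing Davey--Stewartson II equation.

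The method of \cite{FKVZ} has been extended to other Schr\"odinger equations in \cite{Kowalski,QS}. Those works start from known global spacetime bounds.

\section{Notation and useful lemmas}\label{S:2}

Implicit constants in $\lesssim$ are absolute unless stated otherwise, and $C(\beta)$ denotes an increasing function of $\beta$. We write $\hat f(\xi,\eta)=\int fe^{-i(x\xi+y\eta)}\,dx\,dy$ and $\langle s\rangle=(1+s^2)^{1/2}$. Points of spacetime are denoted $p=(t,x,y)$. The spectral parameter is $k=k_1+ik_2$, with $\dbar=\partial/\partial\bar k$ and area measure $d^2k$. Finally, $H(x,y)=(4\pi y)^{-1/2}e^{-x^2/4y}1_{y>0}$ is the heat kernel.

We need two Lorentz spaces on $\R^2$, with quasinorms
$$
\|f\|_{L^{3,1}}=\int_0^\infty\bigl|\{|f|>\lambda\}\bigr|^{\frac13}\,d\lambda,\qquad
\|g\|_{L^{3/2,\infty}}=\sup_{\lambda>0}\lambda\bigl|\{|g|>\lambda\}\bigr|^{\frac23}.
$$
The inequalities of H\"older and Chebyshev give
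\begin{equation}\label{Lorentz}
\|fg\|_{L^1}\lesssim\|f\|_{L^{3,1}}\|g\|_{L^{3/2,\infty}}
\quad\text{and}\quad
\|f\|_{L^{3,1}}\le3\|f\|_{L^2}^{\frac23}\|f\|_{L^\infty}^{\frac13}.
\end{equation}

\begin{lemma}[Lorentz gradient bound]\label{L:grad}
If $V\in L^2\cap L^\infty$ and $m$ is a bounded continuous solution of \eqref{heat} on $\R^2$, then
$$
\|\partial_xm\|_{L^\infty}\lesssim\bigl(|k_2|+\|V\|_{L^{3,1}}\bigr)\|m\|_{L^\infty}.
$$
\end{lemma}

\begin{proof}
The area-preserving shear $(x,y)\mapsto(x-2k_1y,y)$ reduces matters to $k_1=0$. By translation, it suffices to estimate $\partial_xm$ at the origin. The function $\psi=e^{ik_2x-k_2^2y}m$ solves $\psi_y=\psi_{xx}+V\psi$. If $\ell|k_2|\le1$, then $|\psi|\le e\|m\|_{L^\infty}$ for $-\ell^2\le y\le0$. The Duhamel formula on this strip yields
$$
|\psi_x(0,0)|\lesssim\Bigl[\ell^{-1}+\int|H_x(-x,-y)|\,|V(x,y)|\,dx\,dy\Bigr]\|m\|_{L^\infty}.
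$$
As $|H_x|\lesssim(x^2+|y|)^{-1}\in L^{3/2,\infty}$, the claim follows from \eqref{Lorentz} on letting $\ell^{-1}\downarrow|k_2|$.
\end{proof}

For $h:\C\to\C$ we set
$$
\cC h(k)=\frac1\pi\int\frac{h(\zeta)}{k-\zeta}\,d^2\zeta,\quad
N(h)=\sup_k\frac1\pi\int\frac{|h(\zeta)|}{|k-\zeta|}\,d^2\zeta,\quad
E(h)=8\int|k_2||h|^2\,d^2k.
$$
Let $\cY$ be the class of bounded measurable $h$ with $E(h)<\infty$, and let $C_0$ be the space of continuous functions on $\C$ that vanish at infinity.

\begin{lemma}\label{L:N}
Let $h\in\cY$. For every disc $D$ of radius $R$,
\begin{equation}\label{disc}
\int_D|h|\,d^2k\lesssim\min\bigl\{\|h\|_{L^\infty}R^2,\ \|h\|_{L^\infty}^{\frac15}E(h)^{\frac25}R^{\frac45}\bigr\}.
\end{equation}
Moreover, $N(h)\lesssim[\|h\|_{L^\infty}E(h)]^{1/3}$ and $\cC h\in C_0$.
\end{lemma}

\begin{proof}
For the second bound in \eqref{disc}, write $|h|\le\|h\|_{L^\infty}^{1/5}(|k_2||h|^2)^{2/5}|k_2|^{-2/5}$ and use H\"older's inequality with $\int_D|k_2|^{-2/3}\,d^2k\lesssim R^{4/3}$. Dividing \eqref{disc} by $R$ and summing over dyadic $R$ bounds $N(h)$. This bound shows that $N(h1_{|k|>R})\to0$ as $R\to\infty$. Hence $\cC h$ is a uniform limit of Cauchy transforms of bounded, compactly supported functions, and these lie in $C_0$.
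\end{proof}

The next lemma is Vekua's similarity principle \cite{Vekua}, adapted to the class $\cY$.

\begin{lemma}\label{L:Vekua}
Given $q,h\in\cY$, there is a unique $f\in C_0$ with $\dbar f=q\bar f+h$, and
\begin{equation}\label{resolvent}
|f(k)|\le\frac{e^{2N(q)}}\pi\int\frac{|h(\zeta)|}{|k-\zeta|}\,d^2\zeta.
\end{equation}
There is also a unique $m\in1+C_0$ with $\dbar m=q\bar m$, and $e^{-N(q)}\le|m|\le e^{N(q)}$.
\end{lemma}

\begin{proof}
Suppose $f$ is a solution, and let $w=\cC(q\bar f/f)$, the quotient being zero where $f=0$. Then $|w|\le N(q)$ and $\dbar(e^{-w}f)=e^{-w}h$. Liouville's theorem gives $e^{-w}f=\cC(e^{-w}h)$, which proves \eqref{resolvent} and uniqueness. The real-linear operator $f\mapsto\cC(q\bar f)$ is compact on $C_0$, by Arzel\`a--Ascoli and the truncation used in Lemma~\ref{L:N}. Existence thus follows from the Fredholm alternative. Taking $h=q$ produces $m=1+f$, and the same argument shows that $m=\exp\cC(q\bar m/m)$.
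\end{proof}

\begin{definition}[Spectral data]\label{D:data}
A \emph{spectral datum} is a function $T\in\cY$ with $T(\bar k)=\overline{T(k)}$. It is \emph{regular} if $T\in C_c^\infty(\C\setminus\R)$. Put
$$
\Theta(p,k)=kx+k^2y-4k^3t,\qquad\theta=-2\Im\Theta,\qquad q(p,k)=T(k)e^{i\theta(p,k)}.
$$
The \emph{Jost functions} of $T$ are the solutions $m(p,\cdot),\,m^*(p,\cdot)\in1+C_0$ of
$$
\dbar m=q\,\overline m\qquad\text{and}\qquad\dbar m^*=-\bar q\,\overline{m^*}.
$$
We also define a real function $u^T\in L^2(\R^2)$ by
$$
\widehat{u^T}(-2k_2,-4k_1k_2)=2\pi i\sgn(k_2)T(k).
$$
\end{definition}

By uniqueness, $m(p,\bar k)=\overline{m(p,k)}$, and likewise for $m^*$. A change of variables shows that $\|u^T\|_{L^2}^2=E(T)$ and that, for regular $T$,
\begin{equation}\label{lin}
S(t)u^T=-\frac2\pi\,\partial_x\int q(p,k)\,d^2k.
\end{equation}
For any spectral datum $T$ there are regular $T_n$ with $\|T_n\|_{L^\infty}\le\|T\|_{L^\infty}$ and $E(T_n-T)\to0$. By Lemma~\ref{L:N} and \eqref{resolvent}, their Jost functions satisfy
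\begin{equation}\label{approx}
\sup_{p,k}|m_n-m|\longrightarrow0.
\end{equation}

\begin{lemma}[Regular data]\label{L:regular}
Let $T$ be regular and let $\tilde u=-\frac2\pi\partial_x\int q\bar m\,d^2k$. Then $\tilde u$ is the solution from Theorem~\ref{T:B} with initial data $\tilde u(0)$, and $\|\tilde u(t)\|_{L^2}^2=E(T)$. For all $t$ and $k$, the function $m$ solves \eqref{heat} with $V=\tilde u(t)$. Moreover,
\begin{equation}\label{m to 1}
\lim_{t\to\infty}\,\sup_{x,y,k}|m-1|=0.
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $T$.

\emph{Step 1: The equations.} This is the dressing method of \cite{ZM}. Differentiating the equation for $m$ and applying Lemma~\ref{L:Vekua} inductively, we see that $m$ is smooth in $p$ with all derivatives bounded. For large $|k|$ we have $m=1+m_1k^{-1}+m_2k^{-2}+\cdots$ with real coefficients, and $\tilde u=-2\partial_xm_1$. Let $\tilde v=-2\partial_ym_1$.

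The function $\psi=e^\Theta m$ solves $\dbar\psi=T\bar\psi$. This equation is preserved by differential operators in $p$ whose coefficients are real and independent of $k$. Therefore
\begin{align*}
f_1&=e^{-\Theta}\bigl[\psi_y-\psi_{xx}-\tilde u\psi\bigr],\\
f_2&=e^{-\Theta}\bigl[\psi_t+4\psi_{xxx}+6\tilde u\psi_x+3(\tilde u_x+\tilde v)\psi\bigr]
\end{align*}
both solve $\dbar f=q\bar f$. The expansion of $m$ gives $f_1=O(|k|^{-1})$, so $f_1=0$; this is \eqref{heat}. The coefficient of $k^{-1}$ in $f_1$ gives $2\partial_xm_2=\partial_ym_1-\partial_x^2m_1-\tilde um_1$. Using this, we find $f_2=O(|k|^{-1})$, and so $f_2=0$. Equating $\psi_{yt}$ and $\psi_{ty}$ now yields
\begin{equation}\label{system}
\tilde u_t+\tilde u_{xxx}+6\tilde u\tilde u_x+3\tilde v_y=0,\qquad\tilde v_x=\tilde u_y.
\end{equation}

\emph{Step 2: Decay.} We claim that
\begin{equation}\label{rho}
\rho(p):=\|q(p,\cdot)\|_{H^{-1}(\C)}\lesssim(1+|t|+|x|+|y|)^{-3/4}.
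\end{equation}
We pair $q$ with $\phi\in H^1(\C)$ and integrate by parts using $\partial_ke^{i\theta}=-\Theta'e^{i\theta}$, where $\Theta'=x+2ky-12k^2t$. If $|x|+|y|\gg1+|t|$, then $|\Theta'|\gtrsim|x|+|y|\gtrsim|\Theta''|$ on $\supp T$, so $\rho\lesssim(|x|+|y|)^{-1}$. It remains to show $\rho\lesssim|t|^{-3/4}$ for $|t|\ge1$.

Let $d(k)$ be the distance from $k$ to the roots of $\Theta'$. These roots are real or complex conjugate, and $\supp T$ avoids $\R$. Hence $|\Theta'|\gtrsim|t|d$ and $|\Theta''/\Theta'|\le2/d$ on $\supp T$. We cut off smoothly at $d\sim\delta=|t|^{-1/2}$ and integrate by parts away from the roots. Using $H^1\subset L^4$, we get
\begin{align*}
\Bigl|\int q\phi\,d^2k\Bigr|&\lesssim\int_{d<2\delta}|\phi|+\frac1{|t|}\int_{\supp T\cap\{d>\delta\}}\frac{|\nabla\phi|}d+\frac{|\phi|}{d}+\frac{|\phi|}{d^2}\\
&\lesssim\bigl(\delta^{\frac32}+|t|^{-1}\delta^{-\frac12}\bigr)\|\phi\|_{H^1},
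\end{align*}
which proves \eqref{rho}.

Fix an open disc $D\supset\supp T$. As $q_x=-2ik_2q$, the Cauchy transforms of $q$, $\bar q$, $q_x$, and $\bar q_x$ are all $O(\rho)$ in $L^2(D)$. The function $f=m-1-\cC q$ solves $\dbar f=q\bar f+q\overline{\cC q}$. Applying \eqref{resolvent} to this equation and to its $x$-derivative gives
$$
\|m-1\|_{L^2(D)}+\|m_x\|_{L^2(D)}\lesssim\rho.
$$
Since $m$ is uniformly H\"older continuous in $k$ and holomorphic off $\supp T$, this and the maximum principle imply \eqref{m to 1}.

Next, $m_1$ is real and $\cC$ is antisymmetric, so
$$
\pi m_1=\int\bar q\,m=\int q+\int\bar q\,\cC q-\int(\cC\bar q)\,q\,(\bar m-1).
$$
The $x$-derivative of the last integral is $O(\rho^2)$ by the bounds just proved. For the middle one,
$$
\partial_x\int\bar q\,\cC q=\frac1\pi\iint\Bigl(1-\frac{\bar k-\bar\zeta}{k-\zeta}\Bigr)\bar q(k)q(\zeta)\,d^2k\,d^2\zeta.
$$
The kernel is a multiple of a fundamental solution of the elliptic operator $\dbar^2$. It therefore maps compactly supported elements of $H^{-1}$ into $H^1_{\rm loc}$, and this term is $O(\rho^2)$ as well. By \eqref{lin} and \eqref{rho},
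\begin{equation}\label{reg scat}
\|\tilde u(t)-S(t)u^T\|_{L^2}\lesssim\|\rho\|_{L^4_{x,y}}^2\lesssim\langle t\rangle^{-1/2}.
\end{equation}

\emph{Step 3: Identification.} By \eqref{reg scat}, both $\tilde u$ and $\tilde u\tilde u_x$ lie in $L^\infty_tL^2$. Eliminating $\tilde v$ from \eqref{system} and taking Fourier transforms on $\{\xi\ne0\}$, we find that $\tilde u\in C_tL^2$ solves \eqref{Duhamel}. As $\int\tilde u^2\tilde u_x=0$, its $L^2$ norm is constant, and \eqref{reg scat} identifies this constant as $E(T)^{1/2}$.

Let $u$ be the solution from Theorem~\ref{T:B} with $u(0)=\tilde u(0)$. Insert a smooth frequency cutoff in $\langle u,\tilde u\rangle$, use \eqref{Duhamel} for both factors, and remove the cutoff; the last step is permitted because $\tilde u_x$ is bounded and uniformly continuous. This gives
$$
\tfrac{d}{dt}\|u-\tilde u\|_{L^2}^2=-2\tfrac d{dt}\langle u,\tilde u\rangle=-6\int(u-\tilde u)^2\tilde u_x\,dx\,dy.
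$$
By Gronwall's inequality, $u=\tilde u$.
\end{proof}

In view of \eqref{approx}, for every spectral datum the function $m$ is continuous and obeys \eqref{m to 1}.

\begin{lemma}[Evolution]\label{L:evolution}
Let $T$ be a spectral datum and let $u_0\in L^2$ be real, with $E(T)\le\|u_0\|_{L^2}^2$. Suppose that at $t=0$ the Jost function $m$ solves \eqref{heat} with $V=u_0$. Then $E(T)=\|u_0\|_{L^2}^2$, and at every time $t$ the function $m$ solves \eqref{heat} with $V=u(t)$.
\end{lemma}

\begin{proof}
Take $T_n$ as in \eqref{approx}, and let $u_n$ be the solutions from Lemma~\ref{L:regular}. Then $\|u_n(0)\|_{L^2}^2=E(T_n)\to E(T)$. Passing to the limit in \eqref{heat}, we see that any weak limit point $V$ of $u_n(0)$ satisfies $Vm=u_0m$. As $m$ has no zeros, $u_n(0)\rightharpoonup u_0$. Thus $\|u_0\|_{L^2}^2\le E(T)$, so equality holds and the convergence is strong. Theorem~\ref{T:B} now gives $u_n(t)\to u(t)$ in $L^2$, and we may pass to the limit in \eqref{heat} at time $t$.
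\end{proof}

Lastly, we recall some properties of the regularized determinant of a Hilbert--Schmidt operator $B$; see \cite[Ch.~9]{Simon} and \cite[\S XI.6]{DS}. The function $\dtwo(1-B)$ is analytic in $B$ and vanishes exactly when $1-B$ is not invertible. It takes the same value at $B=B_1B_2$ and $B=B_2B_1$ if both products are Hilbert--Schmidt. Furthermore,
\begin{align}
\log\dtwo(1-B)&=-\textstyle\sum_{n\ge2}\frac1n\tr B^n\quad\text{if }\|B\|_{\HS}<1,\label{series}\\
d\log\dtwo(1-B)&=-\tr\bigl\{[(1-B)^{-1}-1]\,dB\bigr\},\label{dlog}\\
|\dtwo(1-B)|\,\|(1-B)^{-1}\|&\le\exp\bigl\{C(1+\|B\|_{\HS}^2)\bigr\}.\label{Carleman}
\end{align}

\section{Proof of Theorem~\ref{T:Jost}}\label{S:3}

We prove the following more precise statement.

\begin{proposition}\label{P:direct}
For each real $u_0\in L^1\cap L^2$ there is a spectral datum $T$ with
\begin{equation}\label{T bounds}
\|T\|_{L^\infty}\le C(\beta)\|u_0\|_{L^1}\quad\text{and}\quad E(T)=\|u_0\|_{L^2}^2,
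\end{equation}
whose Jost function $m$ solves \eqref{heat} with $V=u(t)$ for all $t$ and $k$. Writing $p'=(0,x',y')$ and $dp'=dx'\,dy'$, we have
\begin{equation}\label{T formula}
2\pi i\,T(k)=\int u_0(p')\,\overline{m^*(p',k)}\,e^{-i\theta(p',k)}\,dp'\qquad\text{for }k_2>0.
\end{equation}
\end{proposition}

By \eqref{T bounds} and Lemma~\ref{L:N}, $M:=e^{N(T)}\le C(\beta)$. Lemma~\ref{L:Vekua} then gives
\begin{equation}\label{M}
M^{-1}\le|m(p,k)|,\,|m^*(p,k)|\le M\quad\text{for all $p$ and $k$},
\end{equation}
and Theorem~\ref{T:Jost} follows.

We turn to the proposition. In Steps 1--4 we assume that $u_0$ is smooth and supported in a disc $D$ centered at the origin.

\smallskip
\emph{Step 1: The Green's function.} Let $e_k=e^{kx+k^2y}$. For $k_2\ge0$, the function
$$
G_k=H-\frac1{2\pi i}\int_{\bar k}^ke_\lambda\,d\lambda
$$
is a real fundamental solution of $\partial_y-\partial_x^2$. Integrating along the line $\lambda=k_1+i\sigma$, we find
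\begin{equation}\label{g}
g_k:=\frac{G_k}{e_k}=\frac1{2\pi}\int\bigl(1_{y>0}-1_{|\sigma|<k_2}\bigr)e^{i(\sigma-k_2)(x+2k_1y)-(\sigma^2-k_2^2)y}\,d\sigma.
\end{equation}
The integrand has modulus at most $\exp\{-|y|\,\bigl||\sigma|-k_2\bigr|(|\sigma|+k_2)\}$. Consequently,
\begin{equation}\label{g bounds}
\|g_k(\cdot,y)\|_{L^\infty_x}\lesssim|y|^{-\frac12},\qquad
\|g_k(\cdot,y)\|_{L^2_x}^2\lesssim\min\bigl\{|y|^{-\frac12},(k_2|y|)^{-1}\bigr\}.
\end{equation}
On any fixed disc $D'$, it follows that
\begin{equation}\label{g small}
\|g_k\|_{L^2(D')}^2\lesssim_{D'}\frac{\log k_2}{k_2}\ \text{ for }k_2\ge2,\qquad\lim_{|k|\to\infty}\|g_k\|_{L^2(D')}=0.
\end{equation}
To verify the limit when $k_2$ stays bounded, note that $g_k(x,y)=g_{ik_2}(x+2k_1y,y)$ and that $g_{ik_2}$ then ranges over a precompact subset of $L^2(\R\times[-R,R])$ for each $R$.

Define $B_kf=G_k*(u_0f)$ on $L^2(D)$ and $\tau(k)=\dtwo(1-B_k)$. The operator $B_k$ is Hilbert--Schmidt and has a real kernel. It depends smoothly on $k$ in the closed upper half-plane, and it is similar to $f\mapsto g_k*(u_0f)$. Thus $\tau$ is real and continuous, and $\tau\to1$ as $|k|\to\infty$ by \eqref{g small}. For real $k$ we have $G_k=H$, which vanishes for $y<0$. Then $\tr B_k^n=0$ for all $n\ge2$, and so $\tau(k)=1$.

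\smallskip
\emph{Step 2: $\tau\ge1$.} Wherever $\tau(k)\ne0$, set
$$
\psi=(1-B_k)^{-1}e_k\quad\text{and}\quad T(k)=\frac1{2\pi i}\int\frac{u_0\psi}{\bar e_k}\,dx\,dy.
$$
The derivatives of $B_k$ have rank one:
$$
(\dbar B_k)f=\frac{\bar e_k}{2\pi i}\int\frac{u_0f}{\bar e_k},\qquad(\partial_kB_k)f=-\frac{e_k}{2\pi i}\int\frac{u_0f}{e_k}.
$$
As $B_k$ is real, $(1-B_k)^{-1}\bar e_k=\bar\psi$. Using also \eqref{dlog}, we obtain
\begin{equation}\label{dbar psi}
\dbar\psi=T\bar\psi\quad\text{and}\quad\partial_k\log|\tau|=\frac1{2\pi i}\int u_0\,\frac{\psi-e_k}{e_k}.
\end{equation}
Applying $\dbar$ to the second identity and using the first gives
\begin{equation}\label{super}
\Delta_k\log|\tau|=\frac{4T}{2\pi i}\,\overline{2\pi iT}=-4|T|^2.
\end{equation}
If $\tau>0$ throughout the half-plane, the minimum principle therefore shows that $\tau\ge1$.

We apply this to the potentials $\alpha u_0$ with $0\le\alpha\le1$. The corresponding determinants are jointly continuous and tend to $1$ at infinity uniformly in $\alpha$. Hence $\inf_k\tau$ is a continuous function of $\alpha$. It equals $1$ at $\alpha=0$ and never takes a value in $(0,1)$. Thus $\tau\ge1$ for $\alpha=1$.

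\smallskip
\emph{Step 3: Bounds on $T$.} We also have $\tau=\dtwo(1-B_k')$, where
$$
B_k'f=|u_0|^{\frac12}\,g_k*\bigl(|u_0|^{\frac12}\sgn(u_0)f\bigr).
$$
By \eqref{g bounds}, $\bigl\||g_k(\cdot,y)|^2\bigr\|_{L^{3/2}_x}\lesssim|y|^{-2/3}$. Young's inequality in $x$ and the Hardy--Littlewood--Sobolev inequality in $y$ then give
$$
\|B_k'\|_{\HS}\lesssim\|u_0\|_{L^{3/2}}\le\beta^{1/3}.
$$
By Step 2 and \eqref{Carleman}, $\|(1-B_k')^{-1}\|\le C(\beta)$. Since $|u_0|^{1/2}\psi/e_k=(1-B_k')^{-1}|u_0|^{1/2}$, Cauchy--Schwarz yields $|T(k)|\le C(\beta)\|u_0\|_{L^1}$.

We extend $T$ to the lower half-plane by $T(\bar k)=\overline{T(k)}$ and claim that
\begin{equation}\label{Bessel}
E(T)\le\|u_0\|_{L^2}^2.
\end{equation}
A nonnegative superharmonic function dominates its Green potential. Hence \eqref{super} implies
$$
\log\tau(i\kappa)\ge\frac2\pi\int_{\zeta_2>0}\log\Bigl|\frac{i\kappa-\bar\zeta}{i\kappa-\zeta}\Bigr|\,|T(\zeta)|^2\,d^2\zeta.
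$$
By Fatou's lemma, $\liminf_{\kappa\to\infty}\kappa\log\tau(i\kappa)\ge\frac1{4\pi}E(T)$. On the other hand, \eqref{series} and \eqref{g small} give $\log\tau(i\kappa)=-\frac12\tr B_{i\kappa}^2+o(\kappa^{-1})$. Let $U(\xi,y)$ be the Fourier transform of $u_0$ in $x$ alone. By \eqref{g}, the quantity $-\frac12\tr B_{i\kappa}^2$ equals
$$
\frac1{4\pi^2}\iint_{|\sigma'|<\kappa<|\sigma|}\iint_{y>y'}e^{-(\sigma^2-\sigma'^2)(y-y')}\,\overline{U(\sigma-\sigma',y)}\,U(\sigma-\sigma',y')\,dy\,dy'\,d\sigma\,d\sigma'.
$$
By Young's inequality in $y$, this is at most
$$
\frac1{4\pi^2}\iint_{|\sigma'|<\kappa<|\sigma|}\frac{\|U(\sigma-\sigma',\cdot)\|_{L^2}^2}{\sigma^2-\sigma'^2}\,d\sigma\,d\sigma'
=\frac1{4\pi^2}\int\frac1{2\xi}\log\Bigl|\frac{2\kappa+\xi}{2\kappa-\xi}\Bigr|\,\|U(\xi,\cdot)\|_{L^2}^2\,d\xi.
$$
As $U$ is a Schwartz function, $\kappa$ times the right side converges to $\frac1{4\pi}\|u_0\|_{L^2}^2$. This proves \eqref{Bessel}.

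\smallskip
\emph{Step 4: The Jost functions.} Extend $\psi$ to $\R^2$ by $\psi=e_k+G_k*(u_0\psi)$, and to $k_2<0$ by conjugation. Then $\psi/e_k$ solves \eqref{heat} with $V=u_0$. For fixed $(x,y)$ it is continuous in $k\in\C$, because $\psi$ is real for real $k$. It tends to $1$ as $|k|\to\infty$, by \eqref{g small} and Cauchy--Schwarz. In view of \eqref{dbar psi}, it is the Jost function $m$ of $T$ at $t=0$. Lemma~\ref{L:evolution} and \eqref{Bessel} now give \eqref{T bounds}, and \eqref{heat} at all times.

Let $\check\psi$ and $\check T$ be the objects associated with $u_0(-x,-y)$, and set $\psi^*(x,y)=\check\psi(-x,-y)$. Then $\psi^*=1/e_k+G_k(-\,\cdot)*(u_0\psi^*)$. Combining this with $\bar e_k=\bar\psi-G_k*(u_0\bar\psi)$, we find that for $k_2>0$,
\begin{equation}\label{dual}
2\pi i\,\check T=\int u_0\psi^*\bar e_k=\int u_0\bar\psi/e_k=\overline{2\pi i\,T}.
\end{equation}
Thus $\check T=-\overline T$. It follows that $e_k\psi^*$ is the Jost function $m^*$ at $t=0$, and \eqref{dual} becomes \eqref{T formula}.

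\smallskip
\emph{Step 5: General data.} Choose real $u_0^j\in C_c^\infty$ converging to $u_0$ in $L^1\cap L^2$. Along a subsequence, their spectral data $T^j$ converge weak-$*$ in $L^\infty$ to a spectral datum $T$ that obeys \eqref{Bessel} and the first bound in \eqref{T bounds}.

Fix $p$. The functions $m^j(p,\cdot)$ and their $\dbar$-derivatives are uniformly bounded, so they are locally equicontinuous. They satisfy $m^j=1+\cC(q^j\overline{m^j})$. By \eqref{disc}, the region $|\zeta-k|>R$ contributes $O(R^{-1/5})$ to this Cauchy integral, uniformly in $j$. Every locally uniform limit point therefore solves $m=1+\cC(q\bar m)$. The same applies to $m^{*j}$, and by uniqueness,
\begin{equation}\label{mj}
m^j(p,k)\to m(p,k)\quad\text{and}\quad m^{*j}(p,k)\to m^*(p,k)\quad\text{for all $p$ and $k$}.
\end{equation}
Dominated convergence gives \eqref{T formula}, and \eqref{heat} at $t=0$. Lemma~\ref{L:evolution} completes the proof. \qed

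\section{Proof of Theorem~\ref{T:decay}}\label{S:4}

As $u(-t,-x,-y)$ also solves \eqref{KP}, we need only treat $t>0$. Let $T$, $m$, and $m^*$ be as in Proposition~\ref{P:direct}. For $p=(t,x,y)$ and $p'=(0,x',y')$, define
$$
\mu=(12t)^{-\frac13},\qquad k_c=\frac{y-y'}{12t},\qquad s=\mu\Bigl[x-x'+\frac{(y-y')^2}{12t}\Bigr].
$$
These put the phase in Airy normal form:
\begin{equation}\label{normal}
\Theta(p-p',k_c+\mu z)=\Theta(p-p',k_c)+sz-\tfrac13z^3.
\end{equation}

We use rays $\Gamma_s$ that start on the real axis. If $s\ge-1$, then $\Gamma_s$ is the ray $z=-\langle s\rangle^{1/2}+ir$, $r\ge0$. On it, $\Re(sz-\frac13z^3)\le C-\langle s\rangle^{1/2}r^2$. If $s=-b^2$ with $b>1$, then $\Gamma_s$ is the ray $z=ib+e^{3\pi i/4}r$, $r\ge-\sqrt2\,b$. On it,
\begin{equation}\label{saddle}
sz-\tfrac13z^3=-\tfrac23ib^3-br^2-\tfrac13e^{\pi i/4}r^3,
\end{equation}
whose real part is at most $-\frac23br^2$. In both cases,
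\begin{equation}\label{contour}
\int_{\Gamma_s}\bigl|e^{sz-z^3/3}\bigr|\,|z|^j\,|dz|\lesssim\langle s\rangle^{\frac j2-\frac14}\quad\text{for }j=0,1.
\end{equation}
Define
\begin{equation}\label{A}
\cA(p,p')=\frac1\pi\Im\int_{\Gamma_s}e^{sz-z^3/3}\,m(p,k_c+\mu z)\,m^*(p',k_c+\mu z)\,dz.
\end{equation}
When $m=m^*=1$, this is the Airy function $\Ai(s)$. By \eqref{contour} and \eqref{M},
\begin{equation}\label{A bound}
|\Ai(s)|\lesssim\langle s\rangle^{-\frac14},\qquad|\Ai'(s)|\lesssim\langle s\rangle^{\frac14},\qquad|\cA(p,p')|\lesssim M^2\langle s\rangle^{-\frac14}.
\end{equation}

The following identity reduces to the classical formula for $S(t)u_0$ when $\cA$ is replaced by $\Ai(s)$.

\begin{proposition}\label{P:formula}
Let $u_0\in L^1\cap L^2$ be real and let $t>0$. The value of \eqref{A} is unchanged if $\Gamma_s$ is replaced by any $\Gamma_{s'}$. In the sense of distributions,
\begin{equation}\label{formula}
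u(t)=-2\partial_x\Phi,\quad\text{where}\quad\Phi(p)=\mu^2\int\Ai(s)\,\cA(p,p')\,u_0(p')\,dp'.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: A closed form.} Fix $p$ and $p'$, and abbreviate $\Theta(k)=\Theta(p-p',k)$. Let
$$
\psi=e^{\Theta(p,k)}m(p,k),\qquad\psi^*=e^{-\Theta(p',k)}m^*(p',k),\qquad F=\psi\psi^*.
$$
Since $\dbar\psi=T\bar\psi$ and $\dbar\psi^*=-\overline{T\psi^*}$, the function $\dbar F=2i\Im(T\bar\psi\psi^*)$ is purely imaginary. This means that the continuous form $\Im(F\,dk)$ is closed; compare Green's identity in \cite{Vekua}. As $F$ is real on $\R$, this form equals $dW$ for a function $W\in C^1(\C)$ that vanishes on $\R$. Similarly, $\Im(e^{-\Theta}dk)=dW_0$ with $W_0=0$ on $\R$.

On vertical lines, $|e^\Theta|$ is a Gaussian:
$$
\Re\Theta(k)=\Theta(k_1)+12t(k_1-k_c)k_2^2.
$$
Recall that $|F|\le M^2|e^\Theta|$. For $k_1<k_c$, the limit $W_\infty=\lim_{k_2\to\infty}W(k)$ therefore exists and does not depend on $k_1$. Set $a=12t|k_1-k_c|$. We integrate $dW$ vertically from $k$, down to the real axis if $k_1>k_c$ and up to infinity if $k_1<k_c$. For $k_2\ge0$ this gives
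\begin{equation}\label{W}
\bigl|W(k)-W_\infty1_{k_1<k_c}\bigr|\lesssim M^2\,|e^{\Theta(k)}|\,\min\bigl\{a^{-\frac12},(ak_2)^{-1}\bigr\}.
\end{equation}
In particular, $W\to W_\infty$ along every ray $k_c+\mu\Gamma_{s'}$. This proves the first assertion and, by \eqref{normal}, shows that
\begin{equation}\label{W infty}
W_\infty=\pi\mu\,e^{\Theta(k_c)}\cA(p,p').
\end{equation}
Likewise, as $R\to\infty$,
\begin{equation}\label{W0 infty}
W_0(k_c+iR)=\mu\,e^{-\Theta(k_c)}\int_0^{R/\mu}\cos\bigl(sr+\tfrac13r^3\bigr)\,dr\longrightarrow\pi\mu\,e^{-\Theta(k_c)}\Ai(s).
\end{equation}

\emph{Step 2: Factorization.} Let $Q_R=[-R,R]^2\subset\C$ and let $Q_R^+$ be its upper half. By Stokes' theorem,
$$
\int_{Q_R^+}\Im\bigl(\bar Fe^{-\Theta}\bigr)\,d^2k=-\int_{Q_R^+}dW\wedge dW_0=-\oint_{\partial Q_R^+}W\,dW_0.
$$
The bottom side contributes nothing. On the other three sides we use \eqref{W} and $|dW_0|\le|e^{-\Theta}|\,|dk|$. The exponentials cancel, so replacing $W$ by $W_\infty1_{k_1<k_c}$ incurs an error $O(R^{-1}\log R)$. What remains is an integral from $k_c+iR$ to $-R$, which contributes $W_\infty W_0(k_c+iR)$. By \eqref{W infty} and \eqref{W0 infty},
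\begin{equation}\label{factor}
\lim_{R\to\infty}\int_{Q_R^+}\Im\bigl(\bar Fe^{-\Theta}\bigr)\,d^2k=\pi^2\mu^2\Ai(s)\,\cA(p,p').
\end{equation}
For fixed $t$, the convergence is locally uniform in $(x,y,x',y')$.

\emph{Step 3: Reconstruction.} Suppose first that $u_0\in C_c^\infty$, and set
$$
\Phi_R(p)=\frac1{2\pi i}\oint_{\partial Q_R}m\,dk=\frac1\pi\int_{Q_R}q\bar m\,d^2k=\frac2\pi\Re\int_{Q_R^+}q\bar m\,d^2k.
$$
By \eqref{T formula}, we have $q\bar m=\frac1{2\pi i}\int\bar Fe^{-\Theta}u_0(p')\,dp'$ for $k_2>0$. Thus \eqref{factor} shows that $\Phi_R\to\Phi$ locally uniformly in $(x,y)$. On the other hand, \eqref{heat} gives
$$
-2\partial_x\Phi_R=\bigl(u(t)-\partial_y+\partial_x^2\bigr)\,\frac1{2\pi i}\oint_{\partial Q_R}m\,\frac{dk}k.
$$
The normalized contour integral converges to $1$ boundedly and pointwise. Hence $-2\partial_x\Phi_R\to u(t)$ in distributions, which proves \eqref{formula}.

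For general $u_0$, apply \eqref{formula} to the sequence $u_0^j$ from Section~\ref{S:3} and let $j\to\infty$, using \eqref{mj}, \eqref{contour}, \eqref{A bound}, and Theorem~\ref{T:B}.
\end{proof}

In \eqref{formula}, the initial data appear once, and the rest of the integrand is controlled by the scale-invariant quantity $M$. We can now argue in the manner of \cite{FKVZ}.

Assume first that $u_0\in C_c^\infty$. Then $u(t)\in H^2$, so
$$
X:=t\,\|u(t)\|_{L^\infty}
$$
is finite. Lemma~\ref{L:grad} and \eqref{M} give
$$
|\partial_xm(p,k_c+\mu z)|\lesssim M\bigl(\mu|z|+\|u(t)\|_{L^{3,1}}\bigr).
$$
We differentiate \eqref{A} with the contour held fixed, as Proposition~\ref{P:formula} permits. Since $\partial_xs=\mu$ and $\partial_xk_c=0$, the bound \eqref{contour} yields
$$
|\partial_x\cA(p,p')|\lesssim M^2\Bigl[\mu\langle s\rangle^{\frac14}+\langle s\rangle^{-\frac14}\|u(t)\|_{L^{3,1}}\Bigr].
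$$
Combining this with \eqref{A bound} and \eqref{formula}, and then using \eqref{Lorentz} and conservation of the $L^2$ norm, we get
\begin{align*}
\|u(t)\|_{L^\infty}&\lesssim M^2\|u_0\|_{L^1}\Bigl[t^{-1}+t^{-\frac23}\|u(t)\|_{L^{3,1}}\Bigr]\\
&\lesssim M^2\|u_0\|_{L^1}\Bigl[t^{-1}+t^{-\frac23}\|u_0\|_{L^2}^{\frac23}(X/t)^{\frac13}\Bigr].
\end{align*}
The two powers of $t$ agree because the gradient bound holds at the critical exponent $3$. This is what the Lorentz space provides: $H_x$ belongs to $L^{3/2,\infty}$ but not to $L^{3/2}$. Thus
$$
X\lesssim M^2\|u_0\|_{L^1}\bigl[1+\|u_0\|_{L^2}^{2/3}X^{1/3}\bigr],
$$
and Young's inequality gives
$$
X\lesssim\bigl(M^2+M^3\beta^{1/2}\bigr)\|u_0\|_{L^1}.
$$
This is \eqref{decay} for $u_0\in C_c^\infty$. In general, $u^j(t)\to u(t)$ in $L^2$, and so $\|u(t)\|_{L^\infty}\le\liminf_j\|u^j(t)\|_{L^\infty}$. \qed

\section{Proof of Theorem~\ref{T:scat}}\label{S:5}

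Constants in this section may depend on $u_0$. Let $T$ be given by Proposition~\ref{P:direct}, and put $u_\infty=u^T$. By \eqref{T bounds}, $\|u_\infty\|_{L^2}=\|u(t)\|_{L^2}$. To prove scattering forward in time, it therefore suffices to show that
\begin{equation}\label{weak}
S(-t)u(t)\rightharpoonup u^T\quad\text{weakly in $L^2$ as $t\to\infty$.}
\end{equation}

We begin with the asymptotics of $\Phi$. For $v\in\Omega:=\{v\in\R^2:12v_1+v_2^2<0\}$, let $k(v)$ be the root of $v_1+2kv_2-12k^2$ in the upper half-plane, and let $\kappa(v)=\Im k(v)$. The map $v\mapsto k(v)$ is a diffeomorphism of $\Omega$ onto that half-plane. We claim that for each compact $\cK\subset\Omega$ there is a bounded function $n$, independent of $t$, such that with $p=(t,tv)$,
\begin{equation}\label{asym}
t\,\Phi(p)=\frac{\Re q(p,k(v))}{12\kappa(v)}+n(v)+o(1)\quad\text{in }L^1(\cK,dv)\text{ as }t\to\infty.
\end{equation}

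Fix $p'$. For large $t$ and $v\in\cK$ we have $s=-b^2$ with $b\gtrsim t^{1/3}$. The point $k_*=k_c+i\mu b$ is a critical point of $\Theta(p-p',\cdot)$ and satisfies $k_*=k(v)+O(t^{-1})$. As $\Theta''=O(t)$ nearby,
$$
-\tfrac43b^3=2\Im\Theta(p-p',k_*)=-\theta(p-p',k(v))+O(t^{-1}).
$$
Setting $\gamma=\exp\{\frac{3\pi i}4-\frac23ib^3\}$, we deduce that $\gamma^2=-ie^{-i\theta(p-p',k(v))}+o(1)$.

Now insert \eqref{saddle} into \eqref{A} and rescale $r$ by $b^{-1/2}$. By \eqref{m to 1}, the uniform continuity of $m^*(p',\cdot)$, and dominated convergence,
$$
\sqrt{\pi b}\,\cA(p,p')=\Im(\gamma m^*)+o(1)\quad\text{and}\quad\sqrt{\pi b}\,\Ai(s)=\Im\gamma+o(1),
$$
where $m^*=m^*(p',k(v))$. Since $t\mu^2/b=1/(12\mu b)$, this gives
\begin{equation}\label{kernel asym}
t\mu^2\Ai(s)\cA(p,p')=\frac{\Re\bigl[m^*+ie^{-i\theta(p-p',k(v))}m^*\bigr]}{24\pi\kappa(v)}+o(1),
\end{equation}
uniformly for $v\in\cK$.

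By \eqref{A bound}, the left side of \eqref{kernel asym} is $O(|s/(\mu t)|^{-1/2})$ for all $p'$ and $t$. The difference $s/(\mu t)-v_1$ does not depend on $v_1$, so the left side is bounded in $L^1(\cK)$ uniformly in $p'$ and $t$. We may thus integrate \eqref{kernel asym} against $u_0(p')\,dp'$, by dominated convergence. In view of \eqref{T formula}, this proves \eqref{asym} with
$$
n(v)=\frac1{24\pi\kappa(v)}\int u_0(p')\Re m^*(p',k(v))\,dp'.
$$

We now prove \eqref{weak}. The functions $\varphi=u^h$ with $h$ regular are Schwartz and are dense in real $L^2$. Fix one of them, and choose $\cK$ so that $k(\cK)$ is a neighborhood of $\supp h\cap\{k_2>0\}$. By \eqref{linear}, and by non-stationary phase in \eqref{lin},
\begin{equation}\label{test}
\|\partial_xS(t)\varphi\|_{L^\infty}\lesssim_\varphi t^{-1}\quad\text{and}\quad\|\partial_xS(t)\varphi\|_{L^1(\R^2\setminus t\cK)}\to0.
\end{equation}

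Let $T'$ be regular, and put $q'=T'e^{i\theta}$ and $\Phi'=\frac1\pi\int q'\,d^2k$, so that $S(t)u^{T'}=-2\partial_x\Phi'$. For $p=(t,tv)$, the phase $\theta(p,\cdot)$ has the two critical points $k(v)$ and $\overline{k(v)}$, at which its Hessian has eigenvalues $\pm48t\kappa(v)$. Stationary phase gives
$$
t\,\Phi'(p)=\frac{\Re q'(p,k(v))}{12\kappa(v)}+o(1)\quad\text{uniformly on }\cK.
$$
Both $\Phi$ and $\Phi'$ are bounded for $t\ge1$. Hence \eqref{formula}, \eqref{asym}, and \eqref{test} imply
\begin{align*}
&\bigl\langle u(t)-S(t)u^{T'},S(t)\varphi\bigr\rangle\\
&\qquad=2\int_\cK\Bigl[\frac{\Re(q-q')(p,k(v))}{12\kappa(v)}+n(v)\Bigr]\,t\,[\partial_xS(t)\varphi](tv)\,dv+o(1).
\end{align*}
The first term in the bracket contributes at most $C_\varphi E(T-T')^{1/2}$. The contribution of $n$ tends to zero. Indeed, by \eqref{test} we may approximate $n1_\cK$ in $L^1$ by a function in $C_c^\infty$, and for such a function one integration by parts in $v_1$ gains a factor $t^{-1}$. As $\|u^T-u^{T'}\|_{L^2}^2=E(T-T')$, we conclude that
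$$
\limsup_{t\to\infty}\bigl|\langle S(-t)u(t)-u^T,\varphi\rangle\bigr|\lesssim_\varphi E(T-T')^{1/2}.
$$
The right side can be made arbitrarily small, which proves \eqref{weak}.

For $t\to-\infty$, we apply this result to $u(-t,-x,-y)$. By \eqref{dual}, the reflected approximating sequence yields the spectral datum $-\overline T$. Since $u^{-\overline T}(x,y)=u^T(-x,-y)$, undoing the reflection shows that $S(-t)u(t)\to u^T$ as $t\to-\infty$ as well. \qed

\end{document}
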